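# A zero estimate for modular forms modulo a prime, and the parity of the partition function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every arithmetic progression the partition function takes each parity for $\gg X^{4/5}/\log X$ arguments up to $X$. The best previous exponents were $3/4$ for the full sequence and $1/2$ in a general progression. The same bound holds, modulo any prime, for the nonzero coefficients of any weakly holomorphic form of integer weight whose reduction has a pole. In half-integral weight we prove the sharp bound $\sqrt X$ suggested by Bellaïche, Green and Soundararajan. The main tool is a zero estimate that is uniform in the order of the pole.

## 1. Introduction

### Previous results

Bellaïche [Be] proved lower bounds, uniform in the form, for the density of nonzero prime-indexed coefficients of holomorphic modular forms modulo a prime. His stated motivation was to reach weakly holomorphic forms, and in particular the partition function $p(n)$.

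Parkin and Shanks [PS] conjectured that $p(n)$ is odd for half of all $n$. The recent lower bounds for the number of $n\le X$ with $p(n)$ of given parity are as follows.

| Source | Parity | Lower bound |
|---|---|---|
| Bellaïche–Nicolas [BN] | even | $\sqrt X\log\log X$ |
| Bellaïche–Green–Soundararajan [BGS] | odd | $\sqrt X/\log\log X$ |
| Zheng, building on Ono–Swaminathan (see [Wa, §1]) | odd | $\sqrt X$ |
| Wang [Wa], November 2026 | both | $X^{3/4}/(\log X\log\log X)$ |

Ono [On] and Radu [Ra] proved Subbarao's conjecture that both parities occur infinitely often in every arithmetic progression. The quantitative versions known to me in a general progression have exponent $1/2$ (see [Ah]).

For a weakly holomorphic form of half-integral weight that is nonconstant modulo a prime $\ell$, [BGS] gives $\gg\sqrt X/\log\log X$ nonzero coefficients and suggests $\gg\sqrt X$. That paper calls the weakly holomorphic case of integer weight "mysterious". It notes that no lower bound was available for the $j$-function when $3\le\ell\le11$.

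### New results

**Theorem 1.** *For all integers $A\ge1$ and $B$, and each $\varepsilon\in\{0,1\}$,*
$$\#\{0\le n\le X:\ n\equiv B \ (\mathrm{mod}\ A),\ \ p(n)\equiv\varepsilon\ (\mathrm{mod}\ 2)\}\ \gg_A\ \frac{X^{4/5}}{\log X}\qquad(X\to\infty).$$

This follows from a general theorem. Fix a prime $\ell$ and a valuation ring $\mathcal O$ of $\overline{\mathbb Q}\subset\mathbb C$ whose maximal ideal $\lambda$ contains $\ell$. Its residue field is $\mathbb F=\overline{\mathbb F}_\ell$. Put $q=e^{2\pi iz}$ and $q_N=e^{2\pi iz/N}$.

A *form of level $N$* means a weakly holomorphic modular form $f=\sum a(n)q_N^n$ on $\Gamma(N)$, of integer weight, with algebraic coefficients. It is *$\lambda$-integral* if all $a(n)$ lie in $\mathcal O$. A bar denotes reduction modulo $\lambda$.

Throughout, $\ell^t$ is the exact power of $\ell$ dividing $N$. We say that $f$ *has a pole modulo $\lambda$* if, for some $\gamma\in\Gamma_0(\ell^t)$, the series $f|\gamma$ has a term of negative exponent whose coefficient is a unit of $\mathcal O$.

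**Theorem 2.** *Let $f=\sum a(n)q_N^n$ be a $\lambda$-integral form of level $N$ with a pole modulo $\lambda$. For every periodic function $\psi:\mathbb Z\to\mathbb F$,*
$$\#\{1\le n\le X:\ \overline{a(n)}\ne\psi(n)\}\ \gg\ \frac{X^{4/5}}{\log X}\qquad(X\to\infty).$$

For example, $\gg X^{4/5}/\log X$ of the first $X$ coefficients of $j$ are prime to $\ell$, for every $\ell$.

**Theorem 3.** *Let $f=\sum a(n)q^n$ be a weakly holomorphic form on $\Gamma_1(N)$, of integer or half-integral weight, with coefficients in $\mathcal O$. If $\bar f$ is not constant, then*
$$\#\{n\le X:\ \overline{a(n)}\neq0\}\gg\sqrt X\qquad(X\to\infty).$$

Unary theta series show that Theorem 3 is sharp. The method also gives a bound for holomorphic forms that is uniform in the form and holds once $X$ is polynomially large in the weight.

**Theorem 4.** *Let $\ell$ be odd and prime to $N$. There are $c,C>0$, depending only on $N$ and $\ell$, with the following property. If $f=\sum a(n)q^n\in M_k(\Gamma_0(N))$ is $\lambda$-integral and $\bar f\notin\mathbb F[[q^\ell]]$, then*
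$$\#\{n\le X:\ \overline{a(n)}\ne0\}\ \ge\ \frac{cX}{\sqrt k\,\log X}\qquad\text{for all }X\ge Ck^2 .$$

We do not obtain positive density for either parity of $p(n)$. For $p(n)$ modulo an odd prime, we obtain only the bound of Theorem 3.

### The method

Let $R$ be a power of $\ell$, and cut a form into $R$ pieces according to the exponent modulo $R$. A suitable piece has $\asymp R$ conjugates, which are again such pieces. We show that their average order of vanishing modulo $\lambda$ is at most $O(R^2)$, however large the pole of the form is.

We apply this to a Hecke translate $T_pf$. Its pole has order $\asymp p$, but its principal part has boundedly many terms, so only $O(1)$ of the conjugates have a pole. The others therefore vanish to average order $O(R^2+p/R)$. Taking $R\asymp p^{1/3}$ gives $\gg p^{1/3}$ nonzero coefficients with exponent $O(p^{2/3})$. We then sum over primes $p\asymp X^{3/5}$.

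Several ingredients come from earlier work. Radu [Ra] combined the action of $\Gamma_0$ on progressions with the Deligne–Rapoport theorem. Wang [Wa] used Hecke translates of the partition series modulo 2 and counted indices through a large prime factor. Multiplication by an $\ell^r$-th power of a theta series is a standard device, used for instance in [BGS]. The new steps are the uniform height bound (Proposition 8) and the averaging of the pole over conjugates (Proposition 9).

## 2. Preliminaries

We use two standard facts.

**(F1)** The forms in $M_k(\Gamma(N))$ with coefficients in $\mathbb Q(\zeta_N)$ have bounded denominators, span $M_k(\Gamma(N))$ over $\mathbb C$, and are permuted by $\mathrm{SL}_2(\mathbb Z)$ [DR, VII.3]. Hence, for any form $f$ of level $N$, all the series $f|\gamma$ with $\gamma\in \mathrm{SL}_2(\mathbb Z)$ have coefficients in one number field, with bounded denominators.

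**(F2)** If $f$ is a $\lambda$-integral form of level $N$ and $\gamma\in\Gamma_0(\ell^t)$, then $f|\gamma$ is $\lambda$-integral. Moreover $\overline{f|\gamma}=0$ if and only if $\bar f=0$.

For holomorphic forms over $\mathbb Z[\zeta_N]$, (F2) is [DR, VII, Cor. 3.12], which says that $f$ and $f|\gamma$ have the same valuation at each prime above $\ell$ (see also [An, §2]). To extend it, take a basis of the forms in $M_k(\Gamma(N))$ with coefficients in the discrete valuation ring $\mathcal O\cap\mathbb Q(\zeta_N)$. The reductions of its elements are linearly independent, so it is also an $\mathcal O$-basis of the $\lambda$-integral forms. The matrix of $\gamma$ in this basis is invertible over $\mathcal O$. Multiplying by a power of $\Delta$ handles poles.

From now on $R$ denotes a power of $\ell$. For a Laurent series $s=\sum a(n)q_N^n$, put
$$s_b=s_{b,R}=\sum_{n\equiv b\ (\mathrm{mod}\ R)}a(n)q_N^n .$$
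Write $u(\gamma)$ for the upper left entry of a matrix $\gamma$.

**Lemma 5.** *If $f$ has level $N$ and $\gamma\in\Gamma_0(R^2)$, then*
$$f_b|\gamma=(f|\gamma)_{b\,u(\gamma)^2}.$$
*In particular $f_b$ is a form of level $NR^2$. It is holomorphic at the cusps if $f$ is.*

*Proof.* Put $\tau_x=\begin{pmatrix}1&Nx/R\\0&1\end{pmatrix}$, so that
$$f_b=\frac1R\sum_{x \bmod R}e^{-2\pi ibx/R}\,f|\tau_x .$$
Let $\gamma=\begin{pmatrix}u&v\\c&d\end{pmatrix}$ and $y=d^2x$. Then
$$\tau_x\gamma\tau_y^{-1}=\begin{pmatrix}u+cNx/R&\ v+N(dx-uy)/R-cN^2xy/R^2\\ c&d-cNy/R\end{pmatrix}.$$
Since $R^2\mid c$ and $ud\equiv1 \pmod R$, this is an integer matrix congruent to $\gamma$ modulo $N$. Hence $f|\tau_x\gamma=(f|\gamma)|\tau_y$. Substituting $x\equiv u^2y \pmod R$ gives the formula. Rational translations preserve meromorphy and holomorphy at the cusps, which gives the remaining assertions. ∎

## 3. Heights of the pieces

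Fix $N$. We write $j$ and $\Delta$ also for their reductions. Let $\Omega$ be the algebraic closure of $\mathbb F(j)$ inside $\mathbb F((q_N))$. For each $\alpha\in\mathbb F$, fix a valuation $v_\alpha:\Omega\to\mathbb Q\cup\{\infty\}$ extending the order of vanishing at $j=\alpha$.

For $S\subset\Omega$, define the *height*
$$h(S)=\sum_{\alpha\in\mathbb F}\ \sup_{s\in S}\,\max\bigl(0,-v_\alpha(s)\bigr)\ \in[0,\infty].$$
Set $h(S)=\infty$ if $S\not\subset\Omega$, and write $h(s)$ for $h(\{s\})$. The place $j=\infty$ is deliberately left out, so that poles at the cusps cost nothing.

For nonzero $x\in\mathbb F(j)$, $h(x)$ is the degree of the denominator of $x$. Since $j=q^{-1}+\cdots$, we get
$$\operatorname{ord}_q x\le h(x).\tag{1}$$

For $S\subset\mathbb F((q_N))$, put
$$h_R(S)=h\bigl(\{s_{b,R}:\ s\in S,\ b\in\mathbb Z\}\bigr),$$
so that $h_1=h$. Let $SS'$ denote the set of products. The ultrametric inequality and the identity $(ss')_b=\sum_{a \bmod R} s_a\,s'_{b-a}$ give
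$$h_R(SS'),\ h_R(S\cup S')\ \le\ h_R(S)+h_R(S'),\qquad h_R(\operatorname{span}_{\mathbb F}S)=h_R(S).\tag{2}$$
If $d\mid R$, then $(s^d)_{b,R}$ equals $(s_{b/d,\,R/d})^d$ when $d\mid b$, and is zero otherwise. Therefore
$$h_R(\{s^d:s\in S\})=d\,h_{R/d}(S)\qquad(d\mid R).\tag{3}$$

Let $E$ be the Eisenstein series $E_{\ell-1}$ if $\ell\ge5$, and $E_4$ if $\ell\le3$. Let $w$ be its weight. Then $\bar E=1$, and $E^{12}/\Delta^w$ is a polynomial in $j$ with $\ell$-integral coefficients. So, modulo $\lambda$,
$$\Delta^{-w}\in\mathbb F[j],\qquad h(\Delta^{-1})=0,\qquad h(\Delta)<\infty.\tag{4}$$

**Lemma 6.** *Let $Q$ be a power of $\ell$, and let $\mu=[\mathrm{SL}_2(\mathbb Z):\Gamma_0(Q)]\le 2Q$.*

*(a) If $x$ is a $\lambda$-integral weakly holomorphic modular function on $\Gamma_0(Q)$, then $\bar x\in\mathbb F(j)$.*

*(b) Let $V_n$ be the set of reductions of those $x$ for which $x\Delta^n$ is holomorphic at all cusps. Then $h(V_n)\le n\mu$.*

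Part (a) is well known from Serre's theory of $\ell$-adic modular forms. We include a proof.

*Proof.* (a) Let $K$ be a number field containing the coefficients of $x$, and let $\pi$ be a uniformizer of $\mathfrak o=\mathcal O\cap K$. Then $x\in K(j,j_Q)$, where $j_Q(z)=j(Qz)$.

Let $L$ be the completion of the fraction field of $\mathfrak o[[q]]$ for the $\pi$-adic valuation, and let $L_0$ be the closure of $K(j)$ in $L$. The reduction of $j$ is transcendental, so the residue field of $L_0$ is $(\mathfrak o/\pi)(j)$.

The modular polynomial $\Phi_Q(j,Y)\in\mathbb Z[j][Y]$ is monic in $Y$. One root is $j_Q=q^{-Q}+\cdots$. The other roots are of the form $j((az+b)/d)$ with $a/d<Q$. Hence $\partial_Y\Phi_Q(j,j_Q)$ has leading coefficient $1$ and is nonzero modulo $\pi$.

Since $j_Q\equiv j^Q \pmod\ell$, Hensel's lemma gives a root in $L_0$ congruent to $j^Q$. By uniqueness in $L$, this root is $j_Q$. Thus $x\in L_0$, which proves (a).

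(b) Let $x$ be as in the definition of $V_n$. The product
$$\prod_{\gamma\in\Gamma_0(Q)\backslash \mathrm{SL}_2(\mathbb Z)}(T-x|\gamma)$$
is a polynomial in $\overline{\mathbb Q}[j,T]$ of degree at most $n\mu$ in $j$. Scale it so that its coefficients lie in $\mathcal O$ and are not all in $\lambda$. Its reduction is nonzero and vanishes at $T=\bar x$. By Gauss's lemma, the denominator of $\bar x$ divides the leading $T$-coefficient of this reduction. So $h(\bar x)\le n\mu$.

Now $V_n$ is a vector space over the infinite field $\mathbb F$. Given finitely many of its elements, a generic linear combination has, at each $\alpha$, the largest of their pole orders. Hence $h(V_n)\le n\mu$. ∎

Call a set $S$, or a single series, *moderate* if $h_R(S)=O(R^2)$ as $R$ runs over $1,\ell,\ell^2,\dots$. By (2), finite unions, finite products and linear spans of moderate sets are moderate.

**Lemma 7.** *The reduction of a $\lambda$-integral holomorphic modular form $F$ of level $N$ is moderate.*

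*Proof.* Let $k$ be the weight of $F$, put $Q=\ell^tR^2$, and set
$$\mathcal X=\{(F_b|\gamma)^{12}/\Delta^k:\ b \bmod R,\ \gamma\in\Gamma_0(Q)\}.$$
By Lemma 5 and (F2), this is a finite set of $\lambda$-integral modular functions, permuted by $\Gamma_0(Q)$. Let $d=|\mathcal X|$, and let $c_1,\dots,c_d$ be the elementary symmetric functions of $\mathcal X$. Then $\bar c_i\in V_{ki}$, so $\bar c_i^{\,d!/i}\in V_{k\cdot d!}$.

Each $\bar x\in\overline{\mathcal X}$ is a root of $T^d-\bar c_1T^{d-1}+\dots\pm\bar c_d$. Thus $\bar x\in\Omega$, and
$$-v_\alpha(\bar x)\le\max_i\bigl(-v_\alpha(\bar c_i)/i\bigr).$$
Lemma 6 now gives $h(\overline{\mathcal X})\le h(V_{k\cdot d!})/d!\le 2kQ$. Since $\bar F_b^{12}\in\Delta^k\,\overline{\mathcal X}$, we conclude that
$$12\,h_R(\bar F)\le 2k\ell^tR^2+k\,h(\Delta).\qquad∎$$

This bound is the product of the weight and $R^2$, which is too weak for varying forms. The Frobenius identity (3) removes the loss.

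**Proposition 8.** *(a) If $s$ is moderate, then $h_R(\{s^n:0\le n<R\})=O(R^2)$.*

*(b) If $f_1,\dots,f_m$ are $\lambda$-integral forms of level $N$, then the whole module $\mathbb F[j]\bar f_1+\dots+\mathbb F[j]\bar f_m$ is moderate.*

*Proof.* (a) The set $S=\{1,s,\dots,s^{\ell-1}\}$ is moderate. Let $R=\ell^r$. Writing $n$ in base $\ell$ expresses $s^n$ as $\prod_{i<r}\sigma_i^{\ell^i}$ with $\sigma_i\in S$. By (2) and (3),
$$h_R(\{s^n:0\le n<R\})\le\sum_{i<r}\ell^i\,h_{R/\ell^i}(S)\ll\sum_{i<r}\ell^i\,(R/\ell^i)^2\ll R^2 .$$

(b) By Lemma 7, $\Delta$ is moderate. Write $\Delta^{-1}=\Delta^{R-1}(\Delta^{-1})^R$. By (a), (3) and (4),
$$h_R(\Delta^{-1})\le O(R^2)+R\,h(\Delta^{-1})=O(R^2).$$
Every $\lambda$-integral form is a $\lambda$-integral holomorphic form times a power of $\Delta^{-1}$. Hence its reduction is moderate. In particular $j$ and all the $\bar f_i$ are moderate.

Any power of $j$ can be written $j^{n}(j^{n'})^R$ with $0\le n<R$ and $n'\geq 0$. Since $h(\mathbb F[j])=0$, part (a) together with (2) and (3) shows that $\mathbb F[j]$ is moderate. Now apply (2). ∎

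## 4. The zero estimate

Exponents below refer to powers of $q_N$. An exponent *occurs* in a series over $\mathbb F$ if its coefficient is nonzero.

**Proposition 9.** *Let $g$ be a $\lambda$-integral form of level $N$, and put $S=\{\overline{g|\gamma}:\gamma\in\Gamma_0(\ell^t)\}$. Suppose that:*

1. *$h_R(S)\le H$;*
2. *in each series of $S$, the negative exponents that occur have absolute values summing to at most $D$;*
3. *an exponent $m$ not divisible by $\ell^{e+1}$ occurs in some series of $S$.*

*Put $\kappa=8N\ell^e$. Then at least $R/(2\kappa)$ residue classes modulo $R$ contain an exponent $n$ that occurs in $\bar g$ and satisfies*
$$n\le 2N^3\Bigl(NH+\frac{\kappa D}{R}\Bigr).$$

*Proof.* Put $Q=\ell^tR^2$ and $G=\Gamma_0(Q)/\Gamma(NR^2)$. Let $G_1\subset G$ be the kernel of reduction modulo $N$. Its index is at most $N^3$. The Chinese remainder theorem and the surjectivity of $\mathrm{SL}_2(\mathbb Z)\to \mathrm{SL}_2(\mathbb Z/NR^2)$ give two facts.

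- The groups $\Gamma_0(Q)$ and $\Gamma_0(\ell^t)$ have the same image in $\mathrm{SL}_2(\mathbb Z/N)$.
- The image of $G_1$ under the homomorphism $u:G\to(\mathbb Z/R)^\times$ contains the class of every $\ell$-adic unit congruent to $1$ modulo $\ell^t$. So $|u(G_1)|\ge R/(2N)$.

*Step 1: a nonzero piece.* By the first fact, $m$ occurs in $\overline{g|\gamma_0}$ for some $\gamma_0\in G$. Choose $b$ with $b\,u(\gamma_0)^2\equiv m \pmod R$. By Lemma 5, $g_b|\gamma_0$ has nonzero reduction. By (F2) at level $NR^2$, all the forms
$$g_b|\gamma=(g|\gamma)_{b\,u(\gamma)^2}\qquad(\gamma\in G)$$
are $\lambda$-integral with nonzero reduction.

Let $\omega(\gamma)$ be the least exponent occurring in $\overline{g_b|\gamma}$. Then $\omega(\gamma)$ occurs in $\overline{g|\gamma}$, and
$$\omega(\gamma)\equiv b\,u(\gamma)^2\pmod R.\tag{5}$$

*Step 2: the mean of $\omega$.* The product $\Pi=\prod_{\gamma\in G}g_b|\gamma$ is a weakly holomorphic form on $\Gamma_0(Q)$, of some weight $k'$. Lemma 6(a) gives $\bar\Pi^{12}/\Delta^{k'}\in\mathbb F(j)$. By (4), $\bar\Pi^{12w}\in\mathbb F(j)^\times$.

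This rational function has $q$-order $(12w/N)\sum_\gamma\omega(\gamma)$. By (2) and hypothesis 1, its height is at most $12w|G|H$. So (1) gives
$$\frac1{|G|}\sum_{\gamma\in G}\omega(\gamma)\le NH.\tag{6}$$

*Step 3: $\omega$ is spread over many classes.* Since $\gcd(b,R)\le\ell^e$, a congruence $bu^2\equiv n \pmod R$ has at most $4\ell^e$ solutions $u\in(\mathbb Z/R)^\times$. On each coset of $G_1$, the value $u(\gamma)$ is uniformly distributed over at least $R/(2N)$ units. By (5):

> $(*)$ On each coset of $G_1$, the proportion of $\gamma$ for which $\omega(\gamma)$ lies in a given class modulo $R$ is at most $\kappa/R$.

*Step 4: the poles.* Write $\omega^\pm=\max(0,\pm\omega)$. The form $g|\gamma$ is constant on each coset of $G_1$. By $(*)$ and hypothesis 2, the mean of $\omega^-$ on each coset is at most $\kappa D/R$. With (6), the mean of $\omega^+$ on $G$ is at most $NH+\kappa D/R$. Its mean on $G_1$ is therefore at most
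$$Y=N^3(NH+\kappa D/R).$$

At least half of the $\gamma\in G_1$ thus satisfy $\omega(\gamma)\le2Y$. For these $\gamma$ we have $g|\gamma=g$, so $\omega(\gamma)$ occurs in $\bar g$. By $(*)$, these values meet at least $R/(2\kappa)$ classes modulo $R$. ∎

## 5. Proof of Theorem 2

Let $f=\sum a(n)q_N^n$ have weight $k$ and level $N$. For a prime $p\equiv1\pmod N$ with $p\neq \ell$, put
$$T_pf=p^{k-1}f(pz)+\frac1p\sum_{x \bmod p}f\Bigl(\frac{z+Nx}p\Bigr)=\sum_n\bigl(a(pn)+p^{k-1}a(n/p)\bigr)q_N^n,\tag{7}$$
where $a(n/p)=0$ if $p\nmid n$.

Up to a scalar, this is the sum of $f|\beta$ over $\beta\in\Gamma(N)\backslash\mathcal B_p$, where $\mathcal B_p$ is the set of integer matrices of determinant $p$ congruent to the identity modulo $N$. The set $\mathcal B_p$ is stable under conjugation by $\mathrm{SL}_2(\mathbb Z)$. Hence $T_pf$ has level $N$, and
$$(T_pf)|\gamma=T_p(f|\gamma)\qquad(\gamma\in \mathrm{SL}_2(\mathbb Z)).\tag{8}$$

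**Lemma 10.** *Let $K\ni\zeta_N$ be a number field and $\mathfrak o=\mathcal O\cap K$. Let $\mathcal M$ be the set of forms $F$ of weight $k$ and level $N$ such that $F|\gamma$ has coefficients in $\mathfrak o$ for all $\gamma\in \mathrm{SL}_2(\mathbb Z)$. Then $\mathcal M$ is a finitely generated $\mathfrak o[j]$-module.*

*Proof.* Let $\mathcal M_n$ consist of the $F\in\mathcal M$ with $\Delta^nF$ holomorphic at the cusps. Such an $F$ is determined by a fixed finite set of its coefficients, so $\mathcal M_n$ is a finitely generated $\mathfrak o$-module.

To $F\in\mathcal M_n$ attach the vector of coefficients of $q_N^{-Nn+i}$ in $F|\gamma$, for $0\le i<N$ and $\gamma\in \mathrm{SL}_2(\mathbb Z/N)$. This defines a map to a fixed free $\mathfrak o$-module of finite rank, with kernel $\mathcal M_{n-1}$.

The form $jF\in\mathcal M_{n+1}$ has the same vector as $F$. So the images increase with $n$, and they eventually stabilize. From that point on, $\mathcal M_{n+1}=j\mathcal M_n+\mathcal M_n$. ∎

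*Proof of Theorem 2.* Constants may depend on $f,N,\lambda,\psi$, but on nothing else. Choose $K$ containing $\zeta_N$ and the coefficients of $f$. By (F1), $\ell^af\in\mathcal M$ for some $a$.

Consider all the forms $T_p(f|\gamma)$ with $p$ as above and $\gamma\in\Gamma_0(\ell^t)$. They are $\lambda$-integral by (F2) and (7). They lie in $\ell^{-a}\mathcal M$ by (7) and (8). Since $\mathfrak o[j]$ is noetherian, finitely many of them generate the $\mathfrak o[j]$-module that they span. By Proposition 8(b),
$$\text{the span of all the series }\overline{T_p(f|\gamma)}\text{ is moderate.}\tag{9}$$

Choose $\nu$ such that each $f|\gamma=\sum a_\gamma(n)q_N^n$ has no exponent below $-\nu$. Let $P>\max(\nu,\ell)$ be large. Let $\mathcal P$ be the set of primes in $(P,2P]$ that are congruent to $1$ modulo $N$ and modulo a period of $\psi$. Then $|\mathcal P|\gg P/\log P$. Choose the power $R$ of $\ell$ with $P^{1/3}\le R<\ell P^{1/3}$.

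Take distinct $p,p'\in\mathcal P$, and put $g=T_pf-T_{p'}f$. By (7) and (8), the principal part of $g|\gamma$ is
$$\sum_{n=1}^{\nu}a_\gamma(-n)\bigl(p^{k-1}q_N^{-pn}-p'^{\,k-1}q_N^{-p'n}\bigr).$$
These $2\nu$ exponents are distinct, because $p,p'>\nu$.

The hypotheses of Proposition 9 hold uniformly in $p$ and $p'$:

- By (9), we may take $H\ll R^2$.
- We may take $D=4\nu^2P$.
- Since $f$ has a pole modulo $\lambda$, an exponent $-pn$ with $1\le n\le\nu$ occurs in $\overline{g|\gamma}$ for some $\gamma\in\Gamma_0(\ell^t)$. So any fixed $e$ with $\ell^{e+1}>\nu$ works.

Since $R^2+P/R\ll P^{2/3}$, we obtain $\gg P^{1/3}$ exponents $n\le C_1P^{2/3}$ that occur in $\bar g$. At most $2\nu+1$ of them are $\le0$, and we discard those.

For large $P$, the remaining exponents satisfy $0<n<P$. By (7), the coefficient of $g$ at such an $n$ is $a(pn)-a(p'n)$, which is therefore nonzero modulo $\lambda$. But $\psi(pn)=\psi(p'n)$. So at least one of $pn$ and $p'n$ lies in
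$$\mathcal E=\{m\ge1:\ \overline{a(m)}\ne\psi(m)\}.$$

Split $\mathcal P$ into $\lfloor|\mathcal P|/2\rfloor$ disjoint pairs. The products $pn$ with $p\in\mathcal P$ and $0<n<P$ are all distinct. Hence
$$\#\bigl(\mathcal E\cap[1,\,2C_1P^{5/3}]\bigr)\gg\frac{P^{4/3}}{\log P}.$$
Taking $P=(X/2C_1)^{3/5}$ proves the theorem. ∎

## 6. Proof of Theorem 1

Take $\ell=2$. The form $F=\eta^{-8}$ has weight $-4$ and level $3$. For each $\gamma\in\mathrm{SL}_2(\mathbb Z)$, $F|\gamma$ is a constant multiple of $F$. Also $F|\sigma=F$ for $\sigma=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$. We have
$$F=q^{-1/3}\prod_{n\ge1}(1-q^n)^{-8}\equiv\sum_{n\ge0}p(n)\,q^{8n-1/3}\pmod2.$$
Write $A=2^aM$ with $M$ odd. We isolate the progression in two steps, and check that a pole survives each step.

**The odd part of the modulus.** Put
$$f^{\circ}(z)=\frac1M\sum_{x=0}^{M-1}e^{-2\pi i(8B-1/3)x/M}\,F\Bigl(z+\frac xM\Bigr).$$
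This is the subseries of $F$ formed by the terms $q^{m-1/3}$ with $m\equiv8B\pmod M$.

We have $F(z+x/M)=F|\beta_x$, where $\beta_x=\begin{pmatrix}M&x\\0&M\end{pmatrix}$ has determinant $M^2$. So $f^\circ$ has the odd level $N_0=3M^2$, and
$$f^\circ\equiv\sum_{n\equiv B\ (\mathrm{mod}\ M)}p(n)\,q_{N_0}^{M^2(24n-1)}\pmod 2.$$

With $\delta=\gcd(x,M)$,
$$\beta_x\sigma=\begin{pmatrix}x&-M\\M&0\end{pmatrix}\in \mathrm{SL}_2(\mathbb Z)\begin{pmatrix}\delta&*\\0&M^2/\delta\end{pmatrix}.$$
Hence $F|\beta_x\sigma$ begins with a multiple of $q_{N_0}^{-\delta^2}$. Only $x=0$ gives $\delta=M$. Therefore
$$f^\circ|\sigma=M^{-1}q_{N_0}^{-M^2}+\text{higher terms}.\tag{10}$$

**The power of 2.** Put $R=2^{a+3}$ and $b=M^2(24B-1)$. Let $f=(f^\circ)_{b,R}$, taking exponents with respect to $q_{N_0}$. By Lemma 5, $f$ has level $N=N_0R^2$, and
$$f\equiv\sum_{n\equiv B\ (\mathrm{mod}\ A)}p(n)\,q_N^{R^2M^2(24n-1)}\pmod2.\tag{11}$$

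Since $1-24B\equiv1\pmod8$ is a 2-adic square, there is an odd $u$ with $bu^2\equiv-M^2\pmod R$. Choose $\gamma\in \mathrm{SL}_2(\mathbb Z)$ with
$$\gamma\equiv\sigma \pmod{N_0},\qquad \gamma\equiv\operatorname{diag}(u,u^{-1})\pmod{R^2}.$$
Then $\gamma\in\Gamma_0(R^2)$, and $R^2$ is the exact power of 2 dividing $N$. By Lemma 5, $f|\gamma=(f^\circ|\sigma)_{-M^2,R}$. By (10), this series contains the term $M^{-1}q_{N_0}^{-M^2}$. So $f$ has a pole modulo $\lambda$.

Now apply Theorem 2 to $f$ and use (11). Taking $\psi=0$ counts the odd values of $p(n)$ in the progression. Taking $\psi$ to be the indicator function of the class $R^2M^2(24B-1)$ modulo $24AR^2M^2$ counts the even values. ∎

## 7. Proofs of Theorems 3 and 4

We regard forms on $\Gamma_1(N)$ as forms on $\Gamma(N)$, which only multiplies the exponents by $N$. Let $\theta=\sum_{n\in\mathbb Z}q^{n^2}$.

*Proof of Theorem 3.* In half-integral weight we have $4\mid N$, and $f\theta$ and $\theta^2$ are forms of level $N$ and integer weight. If $\ell=2$, then $f\theta\equiv f$, so in that case we may assume that $f$ has integer weight. Put
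$$g=f\quad\text{in integer weight},\qquad g=f\theta^R=(f\theta)(\theta^2)^{(R-1)/2}\quad\text{otherwise}.$$
The series $\bar\theta^R$ is a series in $q^R$ with constant term $1$. So for every $b$, the pieces $\bar g_b$ and $\bar f_b$ either both vanish or have the same least exponent.

We check the hypotheses of Proposition 9 uniformly in $R$.

- In the second case, $g|\gamma=((f\theta)|\gamma)\,(\theta^2|\gamma)^{(R-1)/2}$, and only $\gamma$ modulo $N$ matters. So in both cases Proposition 8 gives $H\ll R^2$.
- Since $\theta^2$ is holomorphic, we may take $D=O(1)$.
- Some exponent $m\ne0$ occurs in $\bar f$. Let $\ell^e$ be the exact power of $\ell$ dividing $m$. For $R>\ell^e$, the piece $\bar g_m$ is nonzero, and none of its exponents is divisible by $\ell^{e+1}$.

Thus $\gg R$ classes modulo $R$ contain an exponent at most $O(R^2)$ occurring in $\bar g$. The same is then true of $\bar f$. Choose the power $R$ of $\ell$ comparable to a sufficiently small constant times $\sqrt X$. ∎

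*Proof of Theorem 4.* Constants depend only on $N$ and $\ell$. Write $k=12m+k_0$ with $0\le k_0<12$.

Here $t=0$. By (F2) and the basis constructed after it, the reduction of any $\lambda$-integral form in $M_k(\Gamma(N))$ lies in $\Delta^m\operatorname{span}_{\mathbb F}\overline{\mathcal M}$, where $\mathcal M$ is the module of Lemma 10 for weight $k_0$ and $K=\mathbb Q(\zeta_N)$. The twelve sets $\overline{\mathcal M}$ are moderate by Proposition 8(b).

Write $m=m_0+Rm_1$ with $0\le m_0<R$. Proposition 8(a) and (3) give $h_R(\Delta^m)\ll R^2+m$. So for every $\lambda$-integral $g\in M_k(\Gamma(N))$, hypotheses 1 and 2 of Proposition 9 hold with
$$H\ll k+R^2,\qquad D=0.$$

Over all weights, there are only finitely many systems of Hecke eigenvalues modulo $\ell$ on $\Gamma_0(N)$ [Jo]. Each is given by the Frobenius traces of a two-dimensional Galois representation with finite image [DS, Théorème 6.7]. Let $\mathcal P$ be the set of primes $p\nmid N\ell$ that split completely in $\mathbb Q(\zeta_N)$ and in the fields cut out by these representations. By Chebotarev's theorem, $\mathcal P$ has positive density.

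Let $\overline M_k$ be the space of reductions of $\lambda$-integral forms in $M_k(\Gamma_0(N))$. For $p\in\mathcal P$, the only eigenvalue of $T_p$ on $\overline M_k$ is $2\neq0$. So $T_p$ is bijective on $\overline M_k$, and on the stable subspace $\overline M_k\cap\mathbb F[[q^\ell]]$. Hence $\overline{T_pf}\notin\mathbb F[[q^\ell]]$, and hypothesis 3 holds for $g=T_pf$ with $e=0$.

Take $R$ comparable to a sufficiently large constant times $\sqrt k$. Proposition 9 gives $\gg\sqrt k$ integers $0<n\le Y=C_2k$ for which the coefficient of $q^n$ in $\overline{T_pf}$ is nonzero. If $p>Y$, that coefficient is $\overline{a(pn)}$.

For $X\ge Ck^2$ with $C$ large, there are $\gg X/(k\log X)$ primes $p\in\mathcal P$ in $(X/2Y,\,X/Y]$, and they all exceed $Y$. The resulting products $pn$ are distinct and at most $X$. ∎

The factor $k^{-1/2}$ in Theorem 4 cannot be improved in general. If $R\equiv3\pmod4$ is a power of $\ell$, then $\theta^{R+1}\in M_{(R+1)/2}(\Gamma_0(4))$ reduces to $\sum_{x,y} q^{x^2+Ry^2}$. This series has only $O(X/\sqrt R)$ nonzero coefficients up to $X$, for every $X\ge R$.
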